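\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\boldsymbol{P}}
\newcommand{\EE}{\boldsymbol{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Analytic Densities for the KPZ Fixed Point]{A Cameron--Martin Theorem for the Airy Sheet and Analytic Densities for the KPZ Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the heights of the KPZ fixed point at finitely many distinct space-time points have a strictly positive, real analytic joint density, for general initial data. We also decide which finite families of passage times in the directed landscape have a joint density. Both results come from a Cameron--Martin theorem for the Airy sheet. On a compact square, the translations that preserve its null sets are exactly the functions $f(x)+g(y)$ with $f,g\in H^1$, and the law is analytic along them.
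\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}

Let $\cL(x,s;y,t)$, $s<t$, be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, the scaling limit of Brownian last passage percolation. The function $\cS(x,y)=\cL(x,0;y,1)$ is the Airy sheet, and
\begin{equation}\label{eq:kpz}
h_t(y)=\sup_{x\in\R}\{h_0(x)+\cL(x,0;y,t)\}
\end{equation}
is the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR}; see \cite{NQR} for this representation. We are concerned with densities of the finite-dimensional laws of these objects. Two approaches to these laws are available.

The first is through exact formulas. The law of $h_t$ at one time is given by a Fredholm determinant \cite{MQR}. Multi-time formulas were found for special initial data by Johansson and Rahman \cite{JR} and Liu \cite{Liu}, and for compactly supported data by Liao and Liu \cite{LL}. They are contour integrals of infinite series, from which regularity has to be extracted case by case; see for instance \cite[Corollary~1.9]{LLY}, where a multi-time distribution function is shown to be continuous.

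The second is through the Brownian Gibbs property of Corwin and Hammond \cite{CH}. The spatial increments of $h_t$ are locally absolutely continuous with respect to Brownian motion (Sarkar and Vir\'ag \cite{SV}). The two laws are in fact equivalent (Tassopoulos and Sarkar \cite{TS1}), and for the narrow wedge the density is bounded (Dauvergne \cite{Dau}). It is also shown in \cite{TS1} that additive Brownian motion is locally absolutely continuous with respect to the centred Airy sheet. These results concern one time slice. They can be combined with the Markov property, but conditioning on the past gives no smoothness in the earlier heights.

To our knowledge, two basic questions have remained open. Does the KPZ fixed point with general initial data have smooth multi-time densities? Which finite families of values of $\cL$ have a joint density at all? The second question is not vacuous: since geodesics coalesce, the increment of $\cS$ over a rectangle has an atom at zero \cite{BGH,TS1}.

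For a Wiener functional $(X_1,\dots,X_m)$, such questions are treated by Malliavin calculus. One integrates by parts along directions $U_j$ with $\langle DX_i,U_j\rangle=\delta_{ij}$, as in the criterion of Florit and Nualart \cite{FN}. The directed landscape is a black noise \cite{HP}, so there is no underlying white noise to differentiate. In this paper we find directions along which the law of the landscape itself can be differentiated, and we use them to answer both questions.

\subsection{Main Results}

We consider the following class of initial data. It contains narrow wedges and all the deterministic initial data of \cite{MQR}.

\begin{assumption}\label{ass}
Let $0<T<\infty$. The function $h_0\colon\R\to[-\infty,\infty)$ is upper semicontinuous and not identically $-\infty$. Moreover, $h_0(x)\le A+\kappa x^2$ for some $A\in\R$ and $0\le\kappa<1/T$.
\end{assumption}

\begin{theorem}\label{thm:kpz}
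Under Assumption~\ref{ass}, let $q_i=(y_i,s_i)$, $1\le i\le m$, be distinct points of $\R\times(0,T]$. Then $(h_{s_1}(y_1),\dots,h_{s_m}(y_m))$ has a density on $\R^m$ which is real analytic and strictly positive everywhere.
\end{theorem}

Next, let $(p_i,q_i)$, $1\le i\le m$, be distinct pairs of space-time points such that $p_i$ is strictly earlier than $q_i$. Let $G$ be the undirected graph with edges $\{p_i,q_i\}$. Let $G'$ be the bipartite graph obtained from $G$ by splitting each point that is both a starting point and an end point into two vertices, one for each role.

\begin{theorem}\label{thm:dl}
Set $X=(\cL(p_1;q_1),\dots,\cL(p_m;q_m))$.
\begin{enumerate}
\item The law of $X$ is absolutely continuous if and only if $G'$ has no cycle. If $G'$ has a cycle, then the alternating sum of the $X_i$ along it vanishes with positive probability.
\item If $G$ has no cycle, then the density is real analytic and strictly positive everywhere.
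\end{enumerate}
\end{theorem}

The hypothesis of (2) cannot be weakened to that of (1). If $G$ is a triangle, then $G'$ is a path, while the reverse triangle inequality confines $X$ to a half-space.

The third theorem identifies the Cameron--Martin space of the Airy sheet.

\begin{theorem}\label{thm:cm}
Let $M>0$ and $\phi\in C([-M,M]^2)$, and restrict $\cS$ to $[-M,M]^2$.
\begin{enumerate}
\item If $\phi(x,y)=f(x)+g(y)$ with $f,g\in H^1([-M,M])$, then the laws of $\cS+\phi$ and $\cS$ are equivalent. Moreover, $\epsilon\mapsto\EE[\Psi(\cS+\epsilon\phi)]$ is real analytic on $\R$ for every bounded Borel function $\Psi$.
\item For every other $\phi$, the two laws are mutually singular.
\end{enumerate}
\end{theorem}

Let us describe the method. The Airy sheet is a limit of last passage values across non-colliding Brownian motions. If geodesics use only the top $k$ curves in a given window, then lifting these curves by a function $g$ adds $g(y)$ to the sheet. The non-colliding condition between curves $k$ and $k+1$ obstructs repeated integration by parts in this direction. However, lifting the top $k+1,k+2,\dots$ curves has the same effect on the sheet, and each of these lifts is obstructed by a different gap. We therefore estimate a finite difference of order $K$ by using $K$ different lifts, each of them once. For a step $\delta$ we can take $K$ of order $1/\delta$, and this gives analyticity.

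Several ingredients are borrowed. Finite differences were used to obtain densities by Debussche and Romito \cite{DR}. Our bound on the depth of geodesics is a quantitative form of an argument in \cite{DOV}; related bounds appear in \cite{TS0,TS3}. The use of log-concavity is due to Wu \cite{Wu}, and it was applied to last passage across the Airy line ensemble in \cite{DS,TS3}. Steering geodesics by a large bump appears in \cite{TS2}.

\subsection{Notation and Structure}

We write $\|\cdot\|$ for the total variation norm of a signed measure. On a Polish space it is lower semicontinuous under weak convergence. For a measure $\nu$ on a vector space, $\tau_\phi\nu$ is its image under translation by $\phi$, and $\Delta_\phi=\tau_\phi-1$. The space of compactly supported functions in $H^1(\R)$ is denoted by $H^1_c$. A function of two variables is \emph{additive} on a rectangle if it has the form $f(x)+g(y)$ there. Positive constants $C$ and $c$ may change from line to line. They do not depend on the parameters $n,k,K,L,M,\delta$ unless we say so.

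Let $(\tau_\epsilon)_{\epsilon\in\R}$ be a continuous flow on a Polish space. We call a probability measure $\nu$ \emph{regular} for the flow if there is $c>0$ such that
\begin{equation}\label{eq:regular}
\|(\tau_\delta-1)^K\nu\|\le4^{-K}\qquad\text{for all integers $K\ge1$ and all $|\delta|\le c/K$.}
\end{equation}

Section~\ref{sec:pre} recalls the approximation of the Airy sheet and bounds the depth of geodesics. Section~\ref{sec:calc} contains the finite difference estimate and the proof of Theorem~\ref{thm:cm}. Theorems~\ref{thm:kpz} and~\ref{thm:dl} are proved in Section~\ref{sec:dens}. Appendix~\ref{app} shows that regular measures are analytic and quasi-invariant.

\section{Preliminaries}\label{sec:pre}

\subsection{Facts on the Directed Landscape}

Let $\cA=(\cA_1>\cA_2>\cdots)$ be the parabolic Airy line ensemble. The process $(\cA_i(y)+y^2)_{i\ge1}$ is stationary, and $\{\cA_i(0)\}$ is the Airy point process. The following facts are \cite[Definitions~1.2 and~1.4, Lemma~9.1, Corollary~10.7]{DOV} and \cite[Proposition~4.1]{CH}.

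\begin{proposition}\label{prop:facts}
\begin{enumerate}
\item $\cL$ is continuous, and $\cL(x,r;y,t)=\max_z\{\cL(x,r;z,s)+\cL(z,s;y,t)\}$ for $r<s<t$. Its increments over disjoint time intervals are independent, and $\cL(\cdot,s;\cdot,s+r^3)$ has the law of $r\cS(\cdot/r^2,\cdot/r^2)$.
\item The process $\cS(-y,-x)$ has the law of $\cS(x,y)$. The process $\cS(x,y)+(x-y)^2$ is stationary under translations of $\R^2$.
\item $\PP(\sup_{[0,1]^2}|\cS|\ge a)\le Ce^{-ca^{3/2}}$ for $a\ge0$.
\item $\cS(0,\cdot)$ has the law of $\cA_1$. On a compact interval, the law of its increments is absolutely continuous with respect to that of a Brownian motion of variance $2$.
\end{enumerate}
\end{proposition}

\subsection{Approximation by Non-colliding Brownian Motions}

Let $f=(f_1,\dots,f_n)$ be continuous functions on an interval. For $i\ge j$, a \emph{path} from $(a,i)$ to $(b,j)$ is a sequence $a=u_i\le u_{i-1}\le\dots\le u_{j-1}=b$. Its weight is $\sum_{l=j}^i\{f_l(u_{l-1})-f_l(u_l)\}$, and $f[(a,i)\to(b,j)]$ denotes the largest weight. Thus $u_k$ is the time at which the path moves from curve $k+1$ to curve $k$.

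Let $W_1>\dots>W_n$ be $n$ standard Brownian motions started at $0$ and conditioned never to collide. Set $\ell_n=n^{1/3}/2$ and
\begin{align*}
\cA^n_i(y)&=n^{1/6}\{W_i(1+2yn^{-1/3})-2\sqrt n-2yn^{1/6}\},\qquad y\ge-\ell_n,\\
\cS^n(x,y)&=\cA^n[(x-\ell_n,n)\to(y,1)]-n^{2/3},\qquad x,y\in[0,L].
\end{align*}
Here $L>0$ is fixed, and $n$ is always so large that $\ell_n\ge L$.

\begin{proposition}[\cite{DOV}]\label{prop:dov}
\begin{enumerate}
\item As $n\to\infty$, $\cA^n$ converges in law to $\cA$ locally uniformly, and $\cS^n$ converges in law to $\cS$ in $C([0,L]^2)$. Moreover, $\cS^n(0,\cdot)=\cA^n_1$.
\item There is a process $\tilde\cA^n$, with the same law as $\cA^n$ on $[0,L]$, such that for $1\le k\le n$
\[
\cA^n[(L-\ell_n,n)\to(L,k)]-n^{2/3}
=\cA^n_k(L)-\min\sum_{i=1}^k\{\tilde\cA^n_i(u_i)-\tilde\cA^n_i(u_{i-1})\},
\]
where the minimum is over $0=u_0\le\dots\le u_k=L$.
\end{enumerate}
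\end{proposition}

To match these statements with \cite{DOV}, realize $W$ as the melon of independent Brownian motions $B$, as in \cite{OY}. Assertion (1) then follows from Theorems~1.3 and~2.1 and Proposition~4.1 of \cite{DOV}. The path transformation lemma of \cite[Section~5]{DOV} states that
\[
W[(s,n)\to(t,k)]=W_k(t)-\min_{t-s=u_0\le\dots\le u_k=t}\ \sum_{i=1}^k\{\tilde W_i(u_i)-\tilde W_i(u_{i-1})\},
\]
where $\tilde W$ is the melon of $(B_{n+1-i}(t)-B_{n+1-i}(t-\cdot))_{i\le n}$. Assertion (2) is the case $s=2Ln^{-1/3}$, $t=1+s$.

For smooth $v=(v_1,\dots,v_n)$ supported in $(0,L)$, we define the bilinear pairing
\[
\langle v,f\rangle=\frac12\sum_{i=1}^n\int_0^Lv_i'\,df_i=-\frac12\sum_{i=1}^n\int_0^Lv_i''f_i\,dy.
\]
We also define the seminorm
\[
V_k(f)=\sup\bigg|\sum_{i=1}^k\{f_i(u_{i-1})-f_i(u_i)\}\bigg|,
\]
where the supremum is over all non-increasing and all non-decreasing sequences $u_0,\dots,u_k$ in $[0,L]$.

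\begin{lemma}\label{lem:dom}
For real $v$, $1\le k\le n$ and $a\ge0$, we have
\begin{gather}
\EE[\exp\langle v,\cA^n-\EE\cA^n\rangle]\le\exp(\langle v,v\rangle/2),\label{eq:lin}\\
\PP\big(V_k(\cA^n-\EE\cA^n)\ge C\sqrt{kL}+a\big)\le e^{-a^2/(4L)}.\label{eq:V}
\end{gather}
For fixed $i$, $\frac{d}{dy}\EE\cA^n_i(y)\to-2y$ uniformly on $[0,L]$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $0<t_1<\dots<t_r$. With respect to $n$ free Brownian motions, the vector $(W(t_1),\dots,W(t_r))$ has a density proportional to
\[
D(w_1)D(w_r)\prod_{j<r}\pi_j(w_j,w_{j+1})
\]
on the product of the Weyl chambers. Here $D$ is the Vandermonde product, and $\pi_j$ is the probability that independent bridges on $[t_j,t_{j+1}]$ with the given end points do not collide. Every factor is log-concave; for $\pi_j$ this is Pr\'ekopa's theorem.

Harg\'e's inequality \cite{Har} states that if $Y$ has a log-concave density with respect to a centred Gaussian vector $Z$, then $\EE\Psi(Y-\EE Y)\le\EE\Psi(Z)$ for all convex $\Psi$. We apply it at finitely many times and use Fatou's lemma. This bounds the exponential moments of $\langle v,\cA^n-\EE\cA^n\rangle$ and $V_k(\cA^n-\EE\cA^n)$ by those of $\langle v,\beta\rangle$ and $V_k(\beta)$, where the $\beta_i$ are independent Brownian motions of variance $2$. In particular, \eqref{eq:lin} holds.

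The value $\beta[(0,k)\to(L,1)]$ is distributed as a largest GUE eigenvalue \cite{Bar} and has mean at most $C\sqrt{kL}$. Allowing free end points adds at most the oscillations of $\beta_1$ and $\beta_k$. By symmetry, $\EE V_k(\beta)\le C\sqrt{kL}$. Since $V_k(\beta)$ is a supremum of centred Gaussian variables of variance at most $2L$, we have $\EE e^{\lambda V_k(\beta)}\le\exp(C\lambda\sqrt{kL}+\lambda^2L)$ for $\lambda\ge0$. This gives \eqref{eq:V}.

Finally, Harg\'e's inequality gives $\operatorname{Var}\cA^n_i(0)\le n^{1/3}$. As $\cA^n_i(0)$ is tight, $\EE\cA^n_i(0)=O(n^{1/6})$. By Brownian scaling,
\[
\EE\cA^n_i(y)=(2n^{2/3}+\EE\cA^n_i(0))\sqrt{1+2yn^{-1/3}}-2n^{2/3}-2yn^{1/3}.
\]
Differentiating in $y$, we obtain the last assertion.
\end{proof}

\subsection{Truncated Sheets}

Let $1\le k<n$ and $f\in C([-\ell_n,L];\R^n)$. For $x,y\in[0,L]$, let $\Sigma_k(f)(x,y)+n^{2/3}$ be the largest weight of a path from $(x-\ell_n,n)$ to $(y,1)$ with $u_k\le0$. Such a path uses only the top $k$ curves after time $0$. Set
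\[
\varepsilon(k,L)=\limsup_{n\to\infty}\PP\big(\Sigma_k(\cA^n)\ne\cS^n\text{ in }C([0,L]^2)\big).
\]

\begin{lemma}\label{lem:depth}
There is $C_0\ge1$ such that $\varepsilon(k,L)\le Ce^{-ck}$ for $L\ge1$ and $k\ge C_0L^3$. Moreover, $\varepsilon(1,L)\to0$ as $L\downarrow0$.
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be optimal paths for $\cS^n(x,y)$ and $\cS^n(L,L)$, respectively. Their coordinatewise minimum and maximum are paths with the same respective end points, and the sum of the two weights is unchanged. Hence the minimum is optimal for $\cS^n(x,y)$. It follows that if $\Sigma_k(\cA^n)\ne\cS^n$, then $u'_k>0$.

In that case, modify $u'$ by staying on curve $k+1$ from time $u'_k$ to time $L$. This changes the weight by at most $2V_{k+1}(\cA^n)$. By Proposition~\ref{prop:dov}~(2),
\begin{equation}\label{eq:bad}
\cS^n(L,L)\le\cA^n_{k+1}(L)+2V_{k+1}(\cA^n)+V_{k+1}(\tilde\cA^n).
\end{equation}

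The number of Airy points in $[-a,\infty)$ has mean at most $C(1+a^{3/2})$, and it is a sum of independent Bernoulli variables \cite{HKPV}. By the Chernoff bound and stationarity, there is $b>0$ such that
\[
\PP(\cA_{k+1}(L)\ge-5bk^{2/3})\le Ce^{-k/2}.
\]
Proposition~\ref{prop:facts} gives $\PP(\cS(L,L)\le-bk^{2/3})\le Ce^{-ck}$. By Lemma~\ref{lem:dom}, $V_{k+1}(\EE\cA^n)\le L^2+o(1)$ as $n\to\infty$. Hence, if $k\ge C_0L^3$ with $C_0$ large, \eqref{eq:V} yields
\[
\limsup_{n\to\infty}\PP(V_{k+1}(\cA^n)\ge bk^{2/3})\le e^{-ck^{4/3}/L}\le e^{-ck},
\]
and the same bound holds for $\tilde\cA^n$. Outside the corresponding four events, \eqref{eq:bad} fails. This proves the first assertion.

For $k=1$, \eqref{eq:bad} and $\cS^n(0,L)=\cA^n_1(L)$ imply
\[
\cA^n_1(L)-\cA^n_2(L)\le|\cS^n(L,L)-\cS^n(0,L)|+2V_2(\cA^n)+V_2(\tilde\cA^n).
\]
As $n\to\infty$, the left side converges in law to $\cA_1(0)-\cA_2(0)>0$. Each term on the right tends to $0$ in probability when $n\to\infty$ and then $L\downarrow0$. The second assertion follows.
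\end{proof}

We obtain the following known form of coalescence; compare \cite{BGH,BaGH}.

\begin{corollary}\label{cor:add}
For each fixed $z\in\R^2$, the Airy sheet is almost surely additive on some square centred at $z$.
\end{corollary}

\begin{proof}
The function $\Sigma_1(\cA^n)$ is additive, and additivity is a closed condition. So $\cS$ is additive on $[0,L]^2$ with probability at least $1-\varepsilon(1,L)$. By Proposition~\ref{prop:facts}~(2), translating the square changes $\cS$, in law, by an affine function. Thus the same bound holds for every square of side $L$.
\end{proof}

\section{Differential Calculus for the Airy Sheet}\label{sec:calc}

Fix times $t_0<\dots<t_N$, and set $\cL_j(x,y)=\cL(x,t_{j-1};y,t_j)$. Let $\mu_M$ be the law of $(\cL_1,\dots,\cL_N)$ on $C([-M,M]^2)^N$. Let $\cH$ be the space of $\phi=(\phi_1,\dots,\phi_N)$ such that
\begin{equation}\label{eq:dir}
\phi_j(x,y)=f_j(x)+g_j(y)
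\end{equation}
with $f_j,g_j\in H^1_c$. We prove two estimates in this section.

\begin{proposition}\label{prop:diff}
For every $\phi\in\cH$ and $0<\theta<1$, there is $c>0$ such that
\[
\|\Delta_{\delta\phi}^K\mu_M\|\le\theta^K\qquad\text{whenever $K\ge1$, $M\ge1$ and $|\delta|(K+M^3)\le c$.}
\]
\end{proposition}

\begin{proposition}\label{prop:lift}
Let $\phi$ have the form \eqref{eq:dir}, where $f_j$ and $g_j$ are smooth, non-negative and bounded, with bounded first derivatives. For every $0<\eta<1$ there are $C,c>0$ such that
\[
(\tau_{\delta\phi}\mu_M)(E)\le C\big(\mu_M(E)+e^{-cM^3}\big)^{1-\eta}
\]
for all $M\ge1$, $0\le\delta\le M^{-4}$ and Borel sets $E$.
\end{proposition}

The first of these yields the Cameron--Martin theorem.

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
For (1), extend $f$ and $g$ to elements of $H^1_c$. Proposition~\ref{prop:diff} with $N=1$ and $\theta=1/4$ shows that the law of $\cS$ on a fixed square is regular for the translations by $\epsilon\phi$. Now apply Proposition~\ref{prop:app}.

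For (2), suppose first that $\phi$ is not additive. There is then a point $z$ such that $\phi$ is not additive on any relative neighbourhood of $z$. Indeed, otherwise subdivision would show that all rectangular increments of $\phi$ vanish. By Corollary~\ref{cor:add}, additivity near $z$ has probability one for $\cS$ and probability zero for $\cS+\phi$.

Suppose next that $\phi=f(x)+g(y)$ with $g\notin H^1$. Wiener measure is singular to its translate by $g-g(-M)$. By Proposition~\ref{prop:facts}~(4), the increments on the line $x=0$ therefore have mutually singular laws. The case $f\notin H^1$ follows from Proposition~\ref{prop:facts}~(2).
\end{proof}

\subsection{Lifting the Top Curves}

Let $g\ge0$ be smooth and supported in $(0,L)$. Fix integers $1\le K\le k$, and let $n\ge2k$. For $1\le j\le K$, set
\[
k_j=k+j-1,\qquad v^{(j)}_i=\begin{cases}g,&i\le k_j,\\0,&i>k_j.\end{cases}
\]
For $z\in\mathbf C^K$, set
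\[
v^z=\sum_{j=1}^Kz_jv^{(j)},\qquad
\cE_z(f)=\exp\big(\langle v^z,f\rangle-\tfrac12\langle v^z,v^z\rangle\big).
\]
Let $\PP_n$ be the law of $\cA^n$ on $C([-\ell_n,L];\R^n)$. We write $\|\cdot\|_p$ for the norm of $L^p(\PP_n)$.

\begin{lemma}\label{lem:shift}
\begin{enumerate}
\item For real $z$, we have $\Sigma_k(f+v^z)(x,y)=\Sigma_k(f)(x,y)+g(y)\sum_jz_j$.
\item For $z\in[0,\infty)^K$, the density of $\tau_{v^z}\PP_n$ with respect to $\PP_n$ is
\[
\cE_z(f)\prod_{j=1}^K\mathbf 1\{f_{k_j}-f_{k_j+1}>z_jg\text{ on }[0,L]\}.
\]
\item There is $C_1$, depending only on upper bounds for $\int g$ and $\int(g')^2$, with the following property. For all large $n$, $\|\cE_z\|_2\le e^{C_1K}$ whenever $\max_j|z_j|\le2/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding $v^{(j)}$ changes the weight of a path by $g(u_0)-g(u_{k_j})$. If $u_k\le0$, then $u_{k_j}\le0$, so the change is $g(y)$. This proves (1).

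Given its values outside $(0,L)$, the process $\cA^n$ consists of independent Brownian bridges of variance $2$ conditioned on the event $O=\{f_1>\dots>f_n\text{ on }[0,L]\}$. For $z\ge0$, we have $f-v^z\in O$ if and only if $f\in O$ and the $K$ inequalities in (2) hold. Thus (2) follows from the Cameron--Martin formula for bridges.

By Lemma~\ref{lem:dom}, $\langle v^{(j)},\EE\cA^n\rangle\to k_j\int g$ as $n\to\infty$. So, for large $n$ and $\max_j|z_j|\le2/k$,
\[
|\langle\operatorname{Re}v^z,\EE\cA^n\rangle|\le4K\Big(1+\int g\Big).
\]
At most $2k$ components of $v^z$ are non-zero, and each is a multiple of $g$ with a coefficient of modulus at most $2K/k$. Hence $\langle v^z,\overline{v^z}\rangle\le4K\int(g')^2$. Since
\[
|\cE_z(f)|\le\exp\big(\langle\operatorname{Re}v^z,f\rangle+\tfrac12\langle v^z,\overline{v^z}\rangle\big),
\]
Assertion (3) follows from \eqref{eq:lin}.
\end{proof}

Next, we show that many gaps are unlikely to be small together. For $f\in O$, set
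\[
\Gamma_j(f)=\inf_{y:\,g(y)>0}\frac{f_{k_j}(y)-f_{k_j+1}(y)}{g(y)}.
\]
For $J\subset\{1,\dots,K\}$, let $E_J=\{f\in O:\Gamma_j(f)\le\delta\text{ for all }j\in J\}$.

\begin{lemma}\label{lem:gap}
For $0<\delta\le1/k$ and all large $n$, we have $\PP_n(E_J)\le e^{C_1K}(2k\delta)^{|J|/2}$.
\end{lemma}

\begin{proof}
Let $Q=\lfloor1/(k\delta)\rfloor\ge1/(2k\delta)$. Consider the $Q^{|J|}$ vectors $z$ with $z_j\in\{0,2\delta,\dots,2(Q-1)\delta\}$ for $j\in J$ and $z_j=0$ otherwise. Since $\Gamma_j(f+v^z)=\Gamma_j(f)+z_j$, the sets $E_J+v^z$ are disjoint. One of them therefore has probability at most $Q^{-|J|}$. For the corresponding $z$, Lemma~\ref{lem:shift} gives
\[
\PP_n(E_J)=(\tau_{v^z}\PP_n)(E_J+v^z)\le\|\cE_z\|_2\,\PP_n(E_J+v^z)^{1/2}\le e^{C_1K}Q^{-|J|/2}.\qedhere
\]
\end{proof}

\subsection{Finite Differences}

\begin{lemma}\label{lem:key}
There is $C_2$, depending only on $C_1$, such that for $0<\delta\le1/k$ and all large $n$
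\[
\bigg\|\prod_{j=1}^K\Delta_{\delta v^{(j)}}\PP_n\bigg\|\le(C_2k\delta)^{K/4}.
\]
\end{lemma}

\begin{proof}
Let $I(f)$ be the set of $j$ such that $f_{k_j}-f_{k_j+1}>\delta g$ on $[0,L]$. Expand the product and use Lemma~\ref{lem:shift}~(2). On the event $\{I(f)=I\}$, the resulting signed measure has density
\[
\sum_{J\subset I}(-1)^{K-|J|}\cE_{\delta\mathbf 1_J}(f)
=(-1)^{K-|I|}\int_{[0,\delta]^I}\partial_I\cE_z(f)\,dz
\]
with respect to $\PP_n$. Here $\partial_I=\prod_{j\in I}\partial/\partial z_j$, and $z_j=0$ for $j\notin I$.

The function $z\mapsto\cE_z(f)$ is entire. Cauchy's formula on circles of radius $1/k$ and Lemma~\ref{lem:shift}~(3) give $\|\partial_I\cE_z\|_2\le k^{|I|}e^{C_1K}$ on the domain of integration. Moreover, $\{I(f)=I\}\cap O\subset E_{I^c}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:gap}, the total variation is at most
\[
\sum_I(k\delta)^{|I|}e^{C_1K}\PP_n(E_{I^c})^{1/2}
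\le e^{3C_1K/2}\sum_I(k\delta)^{|I|}(2k\delta)^{(K-|I|)/4}.
\]
There are $2^K$ sets $I$, and $k\delta\le1$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
We first treat the law $\nu_M$ of $\cS$ on $[-M,M]^2$ and the direction $\phi(x,y)=g(y)$, where $0\le g\in H^1_c$ and $\delta>0$. Restriction to a smaller square does not increase the total variation. So we may assume that $g$ is supported in $(-M,M)$, at the cost of changing $c$. We translate the square to $[0,L]^2$, where $L=2M$.

Suppose that $g$ is smooth. By Lemma~\ref{lem:shift}~(1), the image under $\Sigma_k$ of the signed measure in Lemma~\ref{lem:key} is $\Delta^K_{\delta\phi}$ applied to the law of $\Sigma_k(\cA^n)$. We replace $\Sigma_k(\cA^n)$ by $\cS^n$ using Lemma~\ref{lem:depth}, and let $n\to\infty$. This gives
\begin{equation}\label{eq:main}
\|\Delta^K_{\delta\phi}\nu_M\|\le(C_2k\delta)^{K/4}+C2^Ke^{-ck}
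\qquad\text{if }\max\{K,C_0L^3\}\le k\le1/\delta.
\end{equation}
Mollification does not increase $\int g$ or $\int(g')^2$. By lower semicontinuity, \eqref{eq:main} therefore holds without the smoothness assumption.

Take $k=\lfloor c_1/\delta\rfloor$ with $c_1=\min\{1,(\theta/2)^4/C_2\}$. The first term in \eqref{eq:main} is then at most $(\theta/2)^K$. If $\delta(K+M^3)$ is small enough, then $k$ exceeds any prescribed multiple of $K+M^3$. So $k$ is admissible, and the second term is also at most $(\theta/2)^K$. This proves the assertion for $\nu_M$ and $\phi$.

By scaling, independence and the symmetry in Proposition~\ref{prop:facts}~(2), the assertion holds for $\mu_M$ when all but one of the functions $f_j,g_j$ vanish and the remaining one is non-negative. These directions span $\cH$. It remains to show that the directions for which the assertion holds for every $\theta$ form a vector space.

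Scalar multiples are covered by $\Delta_{-\phi}=-\tau_{-\phi}\Delta_\phi$. For sums, the identity $\Delta_{\phi+\psi}=\tau_\psi\Delta_\phi+\Delta_\psi$ gives
\[
\|\Delta^K_{\delta(\phi+\psi)}\mu_M\|\le\sum_{j=0}^K\binom Kj\|\Delta^j_{\delta\phi}\Delta^{K-j}_{\delta\psi}\mu_M\|.
\]
In each term, apply the assertion with $\theta'=\theta^2/8$ to a factor of order at least $K/2$. The other factor has operator norm at most $2^{K/2}$. The sum is thus at most $2^K(2\theta')^{K/2}=\theta^K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Again we begin with one Airy sheet and $\phi(x,y)=g(y)$. Multiply $g$ by a smooth cutoff equal to $1$ on $[-M,M]$ and supported in $(-M-1,M+1)$. We may then assume that $\int g+\int(g')^2\le CM$. Translate to $[0,L]$ with $L=2M+2$, and take $K=1$ and $k=\lceil C_0L^3\rceil$.

Let $p>1$ and $0\le\delta\le CM^{-4}$. By Lemma~\ref{lem:dom}, for large $n$,
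\[
\|\cE_\delta\|_p\le\exp(C\delta kM+Cp\delta^2kM)\le C_p.
\]
Let $\Psi$ be a continuous function on $C([-M,M]^2)$ with values in $[0,1]$. We use Lemma~\ref{lem:shift}~(1) and~(2), H\"older's inequality and Lemma~\ref{lem:depth}, and let $n\to\infty$. After enlarging $C_p$, we obtain
\[
\EE\Psi(\cS+\delta\phi)\le C_p\big(\EE\Psi(\cS)+e^{-cM^3}\big)^{1-1/p}.
\]
By approximation in $L^1$ of the sum of the two laws, this extends to Borel functions $\Psi$ with values in $[0,1]$.

Now apply this inequality to the $2N$ functions $f_j,g_j$ in turn. At each step we rescale, use the symmetry of the sheet if necessary, condition on the other sheets, and use Jensen's inequality. The final exponent is $(1-1/p)^{2N}$, which exceeds $1-\eta$ for large $p$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:kpz} and~\ref{thm:dl}}\label{sec:dens}

\subsection{Localization}

We keep the times $t_0<\dots<t_N$. Let $0\le a<b\le N$ and $y\in\R$, and let $h$ satisfy Assumption~\ref{ass} with $T=t_b-t_a$. A \emph{chain} is a vector $x=(x_a,\dots,x_b)$ with $h(x_a)>-\infty$ and $x_b=y$. Its weight is
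\[
w(x)=h(x_a)+\sum_{j=a+1}^b\cL_j(x_{j-1},x_j).
\]
For $\phi$ of the form \eqref{eq:dir}, set
\[
Y(\phi)=\sup_x\bigg\{w(x)+\sum_{j=a+1}^b\phi_j(x_{j-1},x_j)\bigg\}.
\]
We call $Y=Y(0)$ a \emph{passage variable}. By Proposition~\ref{prop:facts}~(1), each coordinate of the vectors in Theorems~\ref{thm:kpz} and~\ref{thm:dl} is a passage variable, provided that the grid contains all the times involved. For $\cL(p_i;q_i)$, we take $h$ to be a narrow wedge.

Let $Y^M(\phi)$ be the same supremum over chains with all coordinates in $[-M,M]$. For large $M$, it is a continuous function of the restriction of $(\cL_j+\phi_j)_j$ to $[-M,M]^2$.

\begin{lemma}\label{lem:loc}
For every $R>0$ there are $C,c>0$ such that, for $M\ge C$, the following holds with probability at least $1-Ce^{-cM^3}$. For all $\phi\in\cH$ with $f_j,g_j$ supported in $[-R,R]$, every chain that leaves $[-M,M]$ has perturbed weight at most $Y^M(\phi)-1$. In particular, $Y(\phi)=Y^M(\phi)$ for all such $\phi$.
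\end{lemma}

\begin{proof}
We may assume that $|y|\le R$. If there is a point $x_*$ with $|x_*|>R$ and $h(x_*)>-\infty$, fix one. Given a chain $x$, define a chain $x'$ as follows. Replace $x_a$ by $x_*$ if $|x_a|>R$, and replace every other coordinate outside $[-R,R]$ by $R+1$. Then $x'$ lies in a fixed bounded set, and the two chains receive the same contribution from $\phi$. Moreover, $h(x_a)-h(x'_a)\le C+\kappa x_a^2$.

Since $\kappa(t_b-t_a)<1$, the Cauchy--Schwarz inequality shows that the quadratic form below is negative definite when $x_b=0$. Hence, for some $c_1>0$ and all chains,
\[
\kappa x_a^2-\sum_{j=a+1}^b\frac{(x_j-x_{j-1})^2}{t_j-t_{j-1}}\le C-2c_1|x|^2.
\]
Fix $\eta>0$. By Proposition~\ref{prop:facts} and a union bound over unit squares, with probability at least $1-C_\eta e^{-c_\eta M^3}$ we have
\[
\Big|\cL_j(u,v)+\frac{(u-v)^2}{t_j-t_{j-1}}\Big|\le\eta(M^2+u^2+v^2)\qquad\text{for all }u,v,j.
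\]
On this event, $w(x)-w(x')\le C-2c_1|x|^2+C\eta(M^2+|x|^2)$, with $C$ independent of $\eta\le1$. If $\eta$ is small, $M$ is large and $|x|>M$, this is at most $-1$.
\end{proof}

In the rest of this section, $X=(X_1,\dots,X_m)$ is a vector of passage variables. We define $X(\phi)$ and $X^M(\phi)$ coordinatewise.

\begin{lemma}\label{lem:flow}
For every $\phi\in\cH$, the law of $\Xi=(X(\epsilon\phi))_{\epsilon\in\R}$ is regular for the shift flow on $C(\R;\R^m)$. In particular, the laws of $X(\epsilon\phi)$, $\epsilon\in\R$, are equivalent.
\end{lemma}

\begin{proof}
The law of $\Xi^M=(X^M(\epsilon\phi))_{\epsilon\in\R}$ is the image of $\mu_M$ under a map which takes translation by $\delta\phi$ to the shift by $\delta$. Let $c_2$ be the constant of Proposition~\ref{prop:diff} for $\theta=1/8$, and choose $M^3=c_2/(2|\delta|)$. Let $K|\delta|\le c$ with $c$ small. By Lemma~\ref{lem:loc}, the $K$th difference of the law of $\Xi$ has total variation at most $8^{-K}+C2^Ke^{-c'M^3}$, where $c'$ does not depend on $c$. Since $M^3\ge c_2K/(2c)$, this is at most $4^{-K}$ when $c$ is small enough. The last assertion follows from Proposition~\ref{prop:app}.
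\end{proof}

\subsection{Analyticity and Positivity}

Let $F^+$ and $F^-$ be smooth, compactly supported functions on $\R\times\{t_0,\dots,t_N\}$. They define a direction in $\cH$ by
\begin{equation}\label{eq:gauge}
\phi_j(x,y)=F^+(y,t_j)-F^-(x,t_{j-1}).
\end{equation}
Its contribution to the weight of a chain is
\begin{equation}\label{eq:gain}
F^+(x_b,t_b)-F^-(x_a,t_a)+\sum_{a<j<b}(F^+-F^-)(x_j,t_j).
\end{equation}
When $F^+=F^-$, this depends only on the end points of the chain.

\begin{proposition}\label{prop:crit}
Suppose that, for each $1\le i\le m$, there is a direction $\phi^i$ of the form \eqref{eq:gauge} which contributes $\delta_{il}$ to every chain of $X_l$, for all $l$. Then $X$ has a real analytic, strictly positive density.
\end{proposition}

\begin{proof}
The vector $X(\epsilon\phi^i)$ is obtained from $X$ by adding $\epsilon$ to the $i$th coordinate. Let $\chi$ be the characteristic function of $X$. By Lemma~\ref{lem:flow},
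\[
|e^{\sqrt{-1}\delta\lambda_i}-1|^K|\chi(\lambda)|\le4^{-K}\qquad\text{if }K|\delta|\le c.
\]
Choose $i$ with $|\lambda_i|$ maximal, and set $\delta=\pi/|\lambda_i|$ and $K=\lfloor c/\delta\rfloor$. We obtain $|\chi(\lambda)|\le Ce^{-c|\lambda|}$. By Fourier inversion, $X$ has a real analytic and Lipschitz continuous density $\rho$.

Suppose that $\rho(z)=0$. Writing $B_r(z)$ for the ball of radius $r$ about $z$, we have $\PP(X\in B_r(z))\le Cr^{m+1}$. For $v\in\R^m$ with $|v|<1$, let $\psi$ be obtained from $\sum_iv_i\phi^i$ by adding a constant $\alpha$ to each of its $N$ components. We fix $\alpha$ so large that Proposition~\ref{prop:lift} applies to $\psi$ for all such $v$. Let $d_i$ be the number of steps in a chain of $X_i$, and put $\zeta=v+\alpha(d_1,\dots,d_m)$. Then $X^M(\delta\psi)=X^M(0)+\delta\zeta$.

For small $\delta>0$, take $M=\delta^{-1/4}$ and $r=e^{-M}$. Choose $\eta$ such that $(m+1)(1-\eta)=m+1/2$. Proposition~\ref{prop:lift} and Lemma~\ref{lem:loc} give
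\[
\PP(X+\delta\zeta\in B_r(z))\le C(r^{m+1}+e^{-cM^3})^{1-\eta}\le Cr^{m+1/2}.
\]
Since $\rho$ is Lipschitz continuous, it follows that
\[
\rho(z-\delta\zeta)\le Cr^{1/2}=C\exp(-\delta^{-1/4}/2).
\]
The analytic function $\delta\mapsto\rho(z-\delta\zeta)$ thus vanishes to infinite order at $0$, and hence identically. As $\zeta$ ranges over an open set, $\rho$ vanishes on an open set. So $\rho\equiv0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}]
Let the grid consist of $t_0=0$ and the times $s_i$. Given $i$, choose $F$ with $F(\cdot,0)=0$ and $F(q_l)=\delta_{il}$ for all $l$. By \eqref{eq:gain}, the direction defined by $F^+=F^-=F$ satisfies the hypothesis of Proposition~\ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dl}~(2)]
Deleting the $i$th edge of $G$ separates $p_i$ from $q_i$. Choose $F$ equal to $1$ on the vertices in the resulting component of $q_i$, and equal to $0$ on all other vertices. Then $F(q_l)-F(p_l)=\delta_{il}$. Apply Proposition~\ref{prop:crit} with $F^+=F^-=F$.
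\end{proof}

\subsection{Existence of Densities}

We finish with the two implications in Theorem~\ref{thm:dl}~(1).

\begin{proof}[Proof of sufficiency]
Suppose that $G'$ has no cycle, and let $\omega>0$ be small. As in the preceding proof, for each $i$ we can find $F^\pm$ with $F^+(q_l)-F^-(p_l)=\delta_{il}$ for all $l$. We take them to be supported within spatial distance $\omega$ of the vertices of $G$. Let $\phi^i$ be the direction \eqref{eq:gauge}, and set $\phi^v=\sum_iv_i\phi^i$.

Let $E_\omega$ be the event that no optimal chain for any $X_l$ has an interior point $(x_j,t_j)$, $a<j<b$, within spatial distance $\omega$ of a vertex at the same time. If an optimal chain passes through a vertex $(z,t_j)$, then $z$ maximizes
\[
u\mapsto\cL(p_l;u,t_j)+\cL(u,t_j;q_l).
\]
The two summands are independent. By Proposition~\ref{prop:facts}, their increments on $[z,z+1]$ are absolutely continuous with respect to Brownian motion. So this event has probability zero. The set of optimal chains is compact by Lemma~\ref{lem:loc}, and hence $\PP(E_\omega)\to1$ as $\omega\downarrow0$.

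On $E_\omega$, continuity and Lemma~\ref{lem:loc} show that the chains with such an interior point fall short of the optimum by a positive random amount. By \eqref{eq:gain}, every other chain of $X_l$ receives exactly $v_l$ from $\phi^v$. Therefore, almost surely on $E_\omega$, we have $X(\phi^v)=X+v$ for all sufficiently small $v$.

On the other hand, Propositions~\ref{prop:diff} and~\ref{prop:app} give, for fixed $M$,
\[
\|\Delta_{\phi^v}\mu_M\|\le\sum_i\|\Delta_{v_i\phi^i}\mu_M\|\to0\qquad\text{as }v\to0.
\]
Together with Lemma~\ref{lem:loc}, this shows that the law of $X(\phi^v)$ converges to that of $X$ in total variation.

Let $Z\subset\R^m$ be a Borel set of Lebesgue measure zero. By Fubini's theorem, $\PP(X+v\in Z)=0$ for almost every $v$. Letting $v\to0$ along such values, we obtain $\PP(X\in Z)\le1-\PP(E_\omega)$. Finally, let $\omega\downarrow0$.
\end{proof}

\begin{proof}[Proof of necessity]
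Let $\sigma_0<\dots<\sigma_\ell$ be the times of the vertices. Choose a grid with $t_{3a}=\sigma_a$, so that each interval $[\sigma_{a-1},\sigma_a]$ is cut into three parts. We call the middle sheet $\cL_{3a-1}$ the $a$th \emph{gate}. By Corollary~\ref{cor:add}, there is $\omega>0$ such that, with positive probability, every gate is additive on $[-\omega,\omega]^2$. Call this event $E$.

Let $g$ be smooth and supported in $[-\omega,\omega]$, with $0\le g\le1$ and $g(0)=1$. Set $\phi_{3a-1}(x,y)=g(x)+g(y)$ for each $a$, and let the other components of $\phi$ vanish. If a chain enters or exits some gate outside $[-\omega,\omega]$, then it receives from $\epsilon\phi$ at least $\epsilon$ less than a chain whose interior coordinates are all $0$. The unperturbed weights are bounded above. Hence, for all sufficiently large $\epsilon$, each supremum $X_i(\epsilon\phi)$ may be restricted to chains that enter and exit every gate in $[-\omega,\omega]$.

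On $E$, the restricted optimization splits at each gate. If $p_i$ has time $\sigma_a$ and $q_i$ has time $\sigma_b$, we obtain
\[
X_i(\epsilon\phi)=U(p_i)+\sum_{a<l<b}H_l+U'(q_i).
\]
Here $U(p_i)$ is the optimum from $p_i$ to gate $a+1$, $H_l$ is the optimum from gate $l$ to gate $l+1$, and $U'(q_i)$ is the optimum from gate $b$ to $q_i$. Each includes the adjacent additive halves of the perturbed gates, and $H_l$ does not depend on $i$. Since
\[
\sum_{a<l<b}H_l=\sum_{0<l<b}H_l-\sum_{0<l\le a}H_l,
\]
$X_i(\epsilon\phi)$ is a function of $p_i$ plus a function of $q_i$. Its alternating sum along a cycle of $G'$ is therefore zero.

Thus, for some deterministic $\epsilon$, the vector $X(\epsilon\phi)$ lies in the corresponding hyperplane with positive probability. By Lemma~\ref{lem:flow}, so does $X$.
\end{proof}

\appendix
\section{Regular Measures for a Flow}\label{app}

For translations of a vector space, it is classical that analytic measures are quasi-invariant; see \cite{Bog}. We prove the version needed above.

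\begin{proposition}\label{prop:app}
Let $\nu$ be regular for the flow $(\tau_\epsilon)$ in the sense of \eqref{eq:regular}. For every bounded Borel function $\Psi$, the function $u(\epsilon)=\int\Psi\circ\tau_\epsilon\,d\nu$ is real analytic, and
\[
\sup_\R|u^{(j)}|\le C^{j+1}j!\sup|\Psi|\qquad\text{for all }j\ge0.
\]
Moreover, the measures $\tau_\epsilon\nu$, $\epsilon\in\R$, are equivalent.
\end{proposition}

\begin{proof}
Let $|\Psi|\le1$. By \eqref{eq:regular}, the $K$th difference of $u$ with step $\delta$ is bounded by $4^{-K}$ when $K|\delta|\le c$.

Let $u=\sum_{l\ge0}u_l$ be a Littlewood--Paley decomposition. For $l\ge1$, $u_l$ is given by the Fourier multiplier $\varphi(2^{-l}\xi)$, where $\varphi$ is smooth and supported in $\{1/2\le|\xi|\le2\}$. Take $\delta=2^{-l-1}\pi$ and $K=\lfloor c/\delta\rfloor$. Then $u_l$ is obtained from the $K$th difference of $u$ by the multiplier $m_K(2^{-l}\xi)$, where
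\[
m_K(\xi)=\varphi(\xi)\big(e^{\sqrt{-1}\pi\xi/2}-1\big)^{-K}.
\]
On the support of $\varphi$, we have $|e^{\sqrt{-1}\pi\xi/2}-1|\ge2\sin(\pi/8)>3/4$. So the $H^1$ norm of $m_K$, and hence the $L^1$ norm of its inverse Fourier transform, is at most $C2^K$. It follows that
\[
\sup|u_l|\le C2^{-K}\le C\exp(-c2^l).
\]
Bernstein's inequality now gives $\sum_l\sup|u_l^{(j)}|\le C^{j+1}j!$. Hence $u$ agrees almost everywhere with an analytic function that satisfies the stated bounds.

If $\Psi$ is continuous, the agreement holds everywhere. The bound for $j=1$ then shows that $\epsilon\mapsto\tau_\epsilon\nu$ is Lipschitz continuous in total variation. Thus $u$ is continuous for every bounded Borel $\Psi$, and the first assertion follows.

Set $\bar\nu=\int_\R\tau_\epsilon\nu\,e^{-\epsilon^2}d\epsilon$. If $\bar\nu(E)=0$, then $(\tau_\epsilon\nu)(E)=0$ for all $\epsilon$, by continuity. Conversely, suppose that $(\tau_s\nu)(E)=0$ for some $s$ and that $\bar\nu(E)>0$. By Fubini's theorem and the continuity of translations in $L^1(\R)$, we have $\bar\nu(E\setminus\tau_\epsilon^{-1}E)\to0$ as $\epsilon\to0$. Hence there are non-zero $\epsilon_j\to0$ such that $E'=\bigcap_j\tau_{\epsilon_j}^{-1}E$ satisfies $\bar\nu(E')>0$. The analytic function $\epsilon\mapsto(\tau_\epsilon\nu)(E')$ vanishes at every point $s-\epsilon_j$, so it vanishes identically. This contradicts $\bar\nu(E')>0$. Therefore every $\tau_s\nu$ is equivalent to $\bar\nu$.
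\end{proof}

\end{document}
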